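\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{clm}{Claim}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\gep}{\epsilon}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\hat}{\widehat}

\begin{document}

\title[Geodesics have directions in every dimension]{Geodesics Have Directions in First Passage Percolation in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In i.i.d.\ first passage percolation on $\ZZ^d$, every semi-infinite geodesic is conjectured to have an asymptotic direction, and every direction is conjectured to occur. Newman derived this from an unproved curvature hypothesis, and the known unconditional results rely on planarity. For all $d\ge2$ and all log-concave passage time densities, including the exponential one, we prove that: (i) the conjecture holds, with a polynomial rate of convergence, (ii) every semi-infinite geodesic has an asymptotically linear Busemann function, and (iii) the wandering exponent, defined uniformly over directions, lies strictly between $1/2$ and $1$. The main step is to show that the limit shape is uniformly convex of power type.
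\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge 2$, and give each nearest-neighbor bond $e$ of $\ZZ^d$ a random passage time $\tau_e\ge0$. For a lattice path $\gamma$ put $T(\gamma)=\sum_{e\in\gamma}\tau_e$, and let $\Delta\gamma$ be its last site minus its first. First passage percolation (FPP) is the study of the metric
\[
T(x,y)=\inf\{T(\gamma):\gamma\text{ joins $x$ to }y\}.
\]
Minimizing paths are \emph{geodesics}. A self-avoiding path $\Gamma=(x_0,x_1,\dots)$ whose finite segments all minimize is a \emph{semi-infinite geodesic}, and its \emph{Busemann function} is
\[
B_\Gamma(x,y)=\lim_{n\to\infty}\big(T(x,x_n)-T(y,x_n)\big).
\]
The following is in force throughout.

\medskip
\noindent{\bf Assumption A.} The $\tau_e$ are i.i.d., with a log-concave density $f$ on $[0,\infty)$.
\medskip

\noindent This covers the exponential law (the Eden--Richardson model), uniform laws, and Gamma laws of shape at least 1. Under Assumption A, any two sites are a.s.\ joined by a unique geodesic. There is also a norm $\mu$ with $\bE T(0,x)\ge\mu(x)$ and $T(0,x)=\mu(x)+o(|x|)$ a.s.; see \cite{ADH17}. Here $|\cdot|$ is the Euclidean norm. The unit ball $\mB$ of $\mu$ is the \emph{limit shape}. We write $\hat x=x/\mu(x)$, and say $\Gamma$ has \emph{direction} $v\in\partial\mB$ if $\hat x_n\to v$. A linear functional $\rho$ is \emph{supporting at} $v$ if $\rho\le\mu$ and $\rho(v)=1$.

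Does every semi-infinite geodesic have a direction, and does every direction have a geodesic? The following is known.
\begin{itemize}
\item[(I)] Newman \cite{Ne95} showed that both answers are positive if $\mB$ is uniformly curved. Curvature is automatic in rotation-invariant continuum models \cite{HN01}. On the lattice it remains a hypothesis, as in the work of Alexander \cite{Al23} in general dimension.
\item[(II)] For $d=2$, Ahlberg and Hoffman \cite{AH16}, building on Damron and Hanson \cite{DH14}, proved that every $B_\Gamma$ is asymptotically linear, and that the limit points of $\hat x_n$ lie in one face of $\mB$.
\item[(III)] Stationarity is not enough. Alexander and Berger \cite{AB18} built a planar ergodic model with an octagonal limit shape, in which all geodesics head toward four of the eight corners. In the example of Brito and Hoffman \cite{BH21}, no geodesic has a direction.
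\item[(IV)] A recent manuscript of OpenAI \cite{OAI26} proves that for $d=2$ and exponential passage times, $\mB$ is strictly convex and has no corners. With (II) this answers both questions for that model. The argument against corners was adapted to planar last passage percolation in \cite{JRS26}.
\end{itemize}

For $d\ge3$ geodesics are not ordered, and the arguments behind (II) are unavailable. Strict convexity of $\mB$ would show that a geodesic turns by $o(1)$ from one dyadic scale to the next, but it would not prevent these turns from adding up. Our main result answers both questions in every dimension.

\begin{theorem}\label{main}
There is $\delta>0$ such that almost surely the following hold.
\begin{itemize}
\item[(i)] Every semi-infinite geodesic $(x_0,x_1,\dots)$ has a direction $v$, and $|\hat x_n-v|=O(|x_n|^{-\delta})$.
\item[(ii)] For every site $x$ and every $v\in\partial\mB$, some semi-infinite geodesic from $x$ has direction $v$.
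\item[(iii)] If $\Gamma$ has direction $v$, then $B_\Gamma(0,w)=\rho_v(w)+o(|w|)$ as $|w|\to\infty$, where $\rho_v$ is the unique supporting functional at $v$.
\end{itemize}
\end{theorem}

For finite geodesics we get bounds on both sides. Let $D(x)$ be the largest distance from the line $\RR x$ of a site on the geodesic from $0$ to $x$. Define the \emph{wandering exponent}
\[
\xi=\inf\big\{b:\ \bP(D(x)\ge|x|^b)\to0\text{ as }|x|\to\infty\big\}.
\]

\begin{theorem}\label{wander}
We have $1/2<\xi<1$. More precisely, there are $c,C,\delta>0$ such that
\begin{itemize}
\item[(i)] $\bP\big(D(x)\ge C|x|^{1-\delta}\big)\le C\exp(-c|x|^{1/6})$ for all sites $x\ne0$;
\item[(ii)] $\bP\big(D(x)\ge|x|^{1/2+\delta}\big)\ge1/2$ for infinitely many sites $x$.
\end{itemize}
\end{theorem}

Newman and Piza \cite{NP95} obtained the upper bound $3/4$, but only in directions where $\mB$ is curved. Licea, Newman and Piza \cite{LNP96} obtained the lower bound $1/(d+1)$, and for modified exponents the bounds $1/2$ in all dimensions and $3/5$ in the plane. Theorem \ref{main} and the upper bound on $\xi$ rest on the following substitute for the curvature hypothesis.

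\begin{theorem}\label{shape}
There are $c>0$ and $p<\infty$ such that for every $v\in\partial\mB$:
\begin{itemize}
\item[(i)] if $\rho$ is supporting at $v$, then $1-\rho(u)\ge c|u-v|^p$ for all $u\in\partial\mB$;
\item[(ii)] there is only one supporting functional at $v$.
\end{itemize}
\end{theorem}

In Section \ref{sec:fluct} we study the passage times along a single geodesic, and show that $T(0,x)$ fluctuates by at least a power of $|x|$. Section \ref{sec:main} contains the main argument. There we grow a sequence of convex bodies, each of which can be reached at a small excess cost over a supporting functional. The fluctuation bound limits this growth, so at most scales no large enlargement is possible. At each such scale we show that geodesics must bend by an amount comparable to the width of the body. A path of linear length can afford this only if the bodies become thin at a geometric rate, and this gives Theorem \ref{shape}(i).

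Several ideas are borrowed. The use of independent trials in parallel strips, followed by a path count with the van den Berg--Kesten inequality, comes from the proof of differentiability in \cite{OAI26}. Path counts of this kind go back to Kesten and to Alexander \cite{Al97}. The telescoping of maxima in Section \ref{sec:fluct} is the device of Dekking and Host \cite{DeH91}, and the comparison of inscribed polygons is in the spirit of Jones \cite{Jo90}. The passage from Theorem \ref{shape}(i) to directions is Newman's argument \cite{Ne95}.

\begin{remark}\rm
We do not obtain $p=2$, so uniform curvature itself remains open. The lower bound in Theorem \ref{wander} is proved along a sequence of sites, not in a prescribed direction. Apart from standard moment and continuity consequences, log-concavity is used only in Section \ref{sec:fluct} and in Lemma \ref{lem:tail}.
\end{remark}

Below, $c$ and $C$ are positive constants which may change from line to line. They depend only on $d$ and $f$ unless we say otherwise.

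\section{A single geodesic: polynomial fluctuations}\label{sec:fluct}

\begin{proposition}\label{prop:fluct}
There is $\chi\in(0,1)$ such that $\bE|T(0,x)-\bE T(0,x)|\ge c|x|^\chi$ for all $x\in\ZZ^d$.
\end{proposition}

We use three classical facts.
\begin{itemize}
\item[(F1)] Marginals of log-concave functions are log-concave \cite{Pr73}.
\item[(F2)] For a log-concave density on $\RR$, the standard deviation, the mean absolute deviation, the interquartile range and the reciprocal of the supremum are comparable, with universal constants. See e.g.\ \cite[Section 5]{LV07}.
\item[(F3)] If a density $g$ on $\RR^m$ satisfies $g(a\vee b)g(a\wedge b)\ge g(a)g(b)$, then increasing functions are positively correlated under $g$ \cite{KR80}. The hypothesis holds for any product of log-concave functions of single coordinates and of differences of two coordinates.
\end{itemize}

\begin{lemma}\label{lem:iqr}
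Let $(W,Z)\in\RR\times\RR^m$ have a log-concave density $g$, and let $\iota(Z)$ be the interquartile range of $W$ given $Z$. Then $\iota(Z)^2\ge c\,\bE\Var(W\mid Z)$ with probability at least $1/4$, where $c$ is universal.
\end{lemma}

\begin{proof}
Let $\omega(r)=\int\min\{g(w,z),g(w+r,z)\}\,dw\,dz$. By (F1) this is log-concave in $r$, and $\omega(0)=1$. Also $\omega(r)=\bE\,\omega_Z(r)$, where $\omega_z$ is the same overlap for the conditional density given $Z=z$. For a unimodal density $g_0$ on $\RR$, the overlap at shift $r\ge0$ is at least $1-r\sup g_0$. It is at most the mass at distance $r/2$ or more from the mean. So by (F2) there is a universal $b$ with
\[
\omega_z(r)\ge\tfrac12\ \text{ for } r\le\iota(z)/b,\qquad \omega_z(r)\le\tfrac14\ \text{ for } r\ge b\,\iota(z).
\]
Choose $a$ with $\bP(\iota>a)\le1/4\le\bP(\iota\ge a)$. Then $\omega(ab)\le1/2$, so $\omega(tab)\le2^{-t}$ for $t\ge1$. It follows that $\bP(\iota\ge tab^2)\le2^{1-t}$, and hence $\bE\Var(W\mid Z)\le C\bE\iota^2\le Ca^2$.
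\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fluct}]
We may assume $4^N\le\|x\|_1<4^{N+1}$ with $N\ge1$. Write $T=T(0,x)$.

\smallskip\noindent
{\it Step 1. Conditioning on the geodesic.}
Let $\gamma=(\gamma_0,\dots,\gamma_L)$ be a self-avoiding path from $0$ to $x$, so that $L\ge4^N$. Let $X=(X_1,\dots,X_L)$ be its successive passage times. Let $\beta_{ij}$ be the infimal time of a path from $\gamma_i$ to $\gamma_j$ using no bond of $\gamma$. Any competing path splits into bonds of $\gamma$ and detours of this kind. Hence $\gamma$ is a geodesic if and only if
\begin{equation}\label{walls}
X_{i+1}+\dots+X_j\le\beta_{ij}\qquad\text{for all }0\le i<j\le L.
\end{equation}
Let $\Omega$ be the convex set of vectors in $\{f>0\}^L$ satisfying \eqref{walls}. It depends on $\gamma$ and on the passage times off $\gamma$. Given these times, and given that $\gamma$ is the geodesic, the law $\nu$ of $X$ is the product law conditioned on $\Omega$. In particular $\nu$ is log-concave.

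For an interval $I$ of indices put
\[
V(I)=\bE_\nu\Var_\nu(T\mid X_i,\ i\notin I).
\]
This is increasing in $I$ and at most $\Var_\nu T$. Our aim is to show that it grows geometrically with the scale of $I$.

\smallskip\noindent
{\it Step 2. The cost of a cut.}
For $i\le4^N$ let $\Omega_i^-$ and $\Omega_i^+$ be the projections of $\Omega$ on the first $i$ and the last $L-i$ coordinates. Let $p_i^-,p_i^+$ be their probabilities under the product law. Let $G_i(X)$ be the probability that $(X_1,\dots,X_i)$, completed by $L-i$ fresh independent passage times, belongs to $\Omega$. Then $G_i\le p_i^+$, so along the geodesic
\[
Y_i:=\log\big(p_i^+/G_i(X)\big)\ge0 .
\]
Summing over the possible geodesics, and integrating out the last $L-i$ coordinates first,
\[
\bE e^{Y_i}\le\sum_\gamma\bE[p_i^-p_i^+]
=\bE\,\#\big\{\gamma:(X_1,\dots,X_i)\in\Omega_i^-,\ (X_{i+1},\dots,X_L)\in\Omega_i^+\big\}.
\]

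Let $\gamma$ be counted on the right, and let $X'\in\Omega$ agree with $X$ in the first $i$ coordinates. Take any path from $0$ to $\gamma_i$, and stop it at its first visit to $\{\gamma_j:j\ge i\}$. The stopped path has the same time under $X$ and $X'$. Since $\gamma$ is a geodesic under $X'$, this time is at least $X_1+\dots+X_i$. So $(\gamma_0,\dots,\gamma_i)$ is a geodesic, and by symmetry so is $(\gamma_i,\dots,\gamma_L)$. Thus $\gamma$ is determined by the site $\gamma_i$, and $\bE e^{Y_i}\le(2i+1)^d$. By Jensen's inequality, for some $C_1=C_1(d)$,
\begin{equation}\label{maxY}
\bE\max_{i\le4^N}Y_i\le C_1N .
\end{equation}

\smallskip\noindent
{\it Step 3. A dichotomy.}
Put $M(I)=\max_{i\in I}Y_i$. Let $I\subset\{1,\dots,4^N\}$ be an interval with consecutive quarters $I_1,\dots,I_4$.

\begin{clm}\label{clm:dich}
There is $\gep=\gep(d)\in(0,1)$ such that if $V(I)\le(1+\gep)\min\{V(I_2),V(I_4)\}$, then $\bE_\nu|M(I_3)-M(I_1)|\ge8C_1$.
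\end{clm}

\begin{proof}[Proof of Claim \ref{clm:dich}]
Let $W=\sum_{i\in I_2}X_i$, and let $\mH$ be generated by the coordinates outside $I_2\cup I_4$. We first show that $W$ fluctuates a lot given $\mH$. For an interval $J$ let $T_J=T-\bE_\nu(T\mid X_i,\ i\notin J)$. In $L^2(\nu)$ we have $\|T_I-T_J\|^2=V(I)-V(J)$ for $J\subset I$, so
\[
\|T_{I_2}-T_{I_4}\|^2\le4\gep V(I).
\]
The variable $T_{I_2}-T_{I_4}$ has mean zero given $\mH$, and its inner product with $W$ is $V(I_2)\ge V(I)/2$. By Cauchy--Schwarz, $\bE_\nu\Var_\nu(W\mid\mH)\ge V(I)/(16\gep)$. Let $w^-<w^+$ be the lower and upper quartiles of $W$ given $\mH$. By Lemma \ref{lem:iqr},
\[
\nu(w^+-w^-\ge r)\ge\tfrac14,\qquad\text{where } r=c\sqrt{V(I)/\gep}
\]
with $c$ universal.

Let $F=\{|T_I|\ge r/2\}$. Chebyshev's inequality gives $\nu(F)\le\eta^2$, where $\eta=2\sqrt\gep/c$. Call $X$ \emph{regular} if $\nu(F\mid X_1,\dots,X_i)\le\eta$ for all $i$. By Doob's inequality, $X$ is regular with probability at least $1-\eta$.

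Fix the coordinates outside $I_2\cup I_4$ so that $w^+-w^-\ge r$. As new variables take
\[
U_j=\sum_{i\in I_2,\,i\ge j}X_i\quad(j\in I_2),\qquad U_j=-\sum_{i\in I_4,\,i\le j}X_i\quad(j\in I_4).
\]
Up to an additive constant, every sum of consecutive $X_i$ equals $0$, $\pm U_j$, or some $U_j-U_{j'}$. So (F3) applies to $U$. Since $W$ is a coordinate of $U$, conditioning on $W\le w^-$ lowers $U$ stochastically, and conditioning on $W\ge w^+$ raises it. By Strassen's theorem \cite{St65} we can couple samples $X^-,X^+$ of these two conditional laws so that $U^-\le U^+$.

Let $i\in I_3$, and suppose a completion $\zeta$ gives $(X_1^+,\dots,X_i^+,\zeta)\in\Omega\setminus F$. We check that then $(X_1^-,\dots,X_i^-,\zeta)\in\Omega\cap F$. The constraints \eqref{walls} ending at or before $i$ hold because $X^-\in\Omega$. Any other constraint meets $I_2$ in a final segment, possibly empty, so it holds because $U^-\le U^+$. Finally, the two vectors agree outside $I$ and their totals differ by at least $r$, so the second lies in $F$.

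If $X^-$ and $X^+$ are both regular, we conclude that $(1-\eta)G_i(X^+)\le\eta\, G_i(X^-)$. That is,
\[
Y_i(X^+)-Y_i(X^-)\ge\log(\eta^{-1}-1)\qquad\text{for all }i\in I_3 .
\]
On the other hand $Y_i(X^+)=Y_i(X^-)$ for $i\in I_1$. So the two values of $M(I_3)-M(I_1)$ differ by at least $\log(\eta^{-1}-1)$. Each of $X^\pm$ has density at most 4 with respect to $\nu(\cdot\mid\mH)$. Averaging over the fixed coordinates, we get
\[
8\,\bE_\nu|M(I_3)-M(I_1)|\ge(\tfrac14-8\eta)\log(\eta^{-1}-1),
\]
which proves the claim when $\gep$ is small.
\end{proof}

\noindent
{\it Step 4. Conclusion.}
For $0\le k\le N$, divide $\{1,\dots,4^N\}$ into intervals of length $4^k$. Let $m_k$ and $u_k$ be the averages of $\bE M(I)$ and $\bE\log V(I)$ over these intervals. For $k\ge1$ let $\pi_k$ be the average probability that the hypothesis of Claim \ref{clm:dich} holds. Since $M(I)-\frac14\sum_aM(I_a)\ge\frac14|M(I_3)-M(I_1)|$, and $V$ is increasing,
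\[
m_k-m_{k-1}\ge2C_1\pi_k,\qquad u_k-u_{k-1}\ge\tfrac14(1-\pi_k)\log(1+\gep).
\]
By \eqref{maxY} we have $\sum_k\pi_k\le N/2$. Therefore $u_N\ge u_0+\frac N8\log(1+\gep)$.

It remains to bound $u_0$. Let $F_0$ be the distribution function of $f$. Given the other coordinates, $X_i$ has the density $f$ truncated at a point above $X_i$. So its conditional variance is at least $cF_0(X_i)^2$. The variables $-\log F_0(\tau_e)$ are standard exponentials, and there are at most $(2d)^n$ self-avoiding paths of length $n$ from $0$. By an exponential moment bound, the largest sum of these variables along such a path has mean at most $2n\log(4d)$. With Jensen's inequality this gives $u_0\ge-C$.

Finally, $T$ is log-concave under $\nu$, so by (F2)
\[
\bE|T-\bE T|\ge c\,\bE\sqrt{\Var_\nu T}\ge c\,e^{u_N/2}\ge c(1+\gep)^{N/16}.\qedhere
\]
\end{proof}

\section{Renormalization, uniform convexity, and directions of geodesics}\label{sec:main}

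Fix $v\in\partial\mB$ and a functional $\rho$ supporting at $v$. No constant below depends on this choice. We measure paths by their \emph{excess time}
\[
H(\gamma)=T(\gamma)-\rho(\Delta\gamma),\qquad H(x,y)=T(x,y)-\rho(y-x).
\]
Then $H$ satisfies the triangle inequality, and $\bE H(x,y)\ge0$. By lattice symmetry, the families $(H(x,y))$ and $(H(-y,-x))$ have the same law.

The construction uses two large integers $R$ and $A$. We fix $R$ in \eqref{Rchoice}, and then $A$ in the proof of Proposition \ref{prop:key}. Until the end of that proof, $c$ and $C$ do not depend on $R$ or $A$.

\subsection{Definition of accessible bodies}

For a random variable $Z$ let $\|Z\|=\inf\{s>0:\bE\exp(Z^+/s)\le2\}$. This is subadditive, and
\begin{equation}\label{orlicz}
\bE Z^+\le\|Z\|,\qquad \bP(Z>t\|Z\|)\le2e^{-t},\qquad\big\|\max_{i\le n}Z_i\big\|\le\log_2(2n)\max_{i\le n}\|Z_i\| .
\end{equation}
Put $m(x)=\|H(0,x)\|$, a subadditive function on $\ZZ^d$. Since $H(0,x)\ge T(0,x)-\bE T(0,x)$, Proposition \ref{prop:fluct} gives
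\begin{equation}\label{mlower}
m(x)\ge c|x|^\chi .
\end{equation}
Define the quantile $Q(x)$ by $\bP(H(0,x)\ge Q(x))=e^{-2}$ for $x\neq0$, and put $Q(0)=0$.

\begin{lemma}\label{lem:tail}
For all $x$ we have $Q(x)\ge0$ and $m(x)\le4Q(x)$.
\end{lemma}

\begin{proof}
Let $x\ne0$, and write $H=H(0,x)$ and $Q=Q(x)$. The set $\{(\tau,t):H\ge t\}$ is convex. Applying (F1) in finite boxes and passing to the limit, we see that $\Psi(t)=-\log\bP(H\ge t)$ is convex. As $H$ has no atoms, $\Psi(H)$ is a standard exponential. So $\Psi(0)\le\Psi(\bE H)\le1$ by Jensen's inequality. Since $\Psi(Q)=2$, it follows that $Q>0$ and $\Psi(t)\ge t/Q$ for $t\ge Q$. Therefore $\bE\exp(H^+/4Q)\le\frac43e^{1/4}<2$.
\end{proof}

A \emph{body} is a compact convex set $K=-K$ containing $[-100A,100A]^d$. We write $|\cdot|_K$ for the norm with unit ball $K$. A lattice step, or the error in rounding a point to a nearest site, has norm at most $1/(100A)$. We say that $K$ is \emph{$s$-accessible}, with \emph{center} $k\in2K\cap\ZZ^d$, if
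\begin{equation}\label{access}
\Big\|\max_{y\in K\cap\ZZ^d}H(0,k+y)\Big\|\le s .
\end{equation}
By symmetry, the same bound then holds for $\max_{y\in K\cap\ZZ^d}H(y,k)$.

Given such $K,k,s$, fix a maximal set of sites with mutual $K$-distances greater than $1/2$, and call them \emph{net points}. Assign to each site $y$ a net point $[y]$ with $|y-[y]|_K\le1/2$. A translate of $tK$ contains at most $(4t+1)^d$ net points. Let
\[
q(y,y')=Q\big([y']-[y]+2k\big).
\]
A vector $x$ is \emph{cheap} if it is the displacement of a lattice path $(y_0,\dots,y_n)$ with $q(y_a,y_b)\le25s$ for all $a\le b$. This is a deterministic notion. The vector $0$ is cheap, since $m(2k)\le2s$ and \eqref{orlicz} give $q(y,y)\le6s$.

The next lemma says that a body can be stretched by a factor of order $R$ along a cheap vector, while its cost grows only by a factor of order $\log R$.

\begin{lemma}\label{lem:enlarge}
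Let $K$ be $s$-accessible, and let $x$ be cheap with $|x|_K\le R+1$. Then there is a $\lambda s$-accessible body $K^+$ with
\[
2K+[-x/2,x/2]\subset K^+\subset CR\,K .
\]
Here $\lambda=C_2\log R\geq 2$, and $C_2$ depends only on $d$.
\end{lemma}

\begin{proof}
We use a theorem of Stromquist and Woodall \cite{SW85}: given $n$ finite nonatomic measures on an interval and $t\in[0,1]$, some union of at most $n$ subintervals carries the fraction $t$ of each measure. Parametrize at unit speed a path witnessing that $x$ is cheap. Apply the theorem to the time it spends moving in each of the $2d$ lattice directions. This expresses $tx$ as a sum of $2d$ increments of the path, some possibly trivial. Move the endpoints of these increments to sites of the path, and then to net points. By Lemma \ref{lem:tail} we obtain a site $z_t$ with
\[
|z_t-tx|_K\le4d,\qquad m(z_t+4dk)\le200ds .
\]

For an integer $i\ge1$, any site $z\in iK$ is a sum of $2i$ sites of $K$, as one sees by rounding equally spaced points of $[0,z]$. So $m(z+2ik)\le2is$. Apply this to $z-z_t$ with $i=4+4d$, and recall that $m(k)\le s$. With $r=12d+9$, we find
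\begin{equation}\label{tube}
m(z+ik)\le Cs\qquad\text{for all sites }z\in[0,x]+4K\text{ and integers } i\in[r-1,3r].
\end{equation}

Let $x'$ be a site nearest to $x/2$, and set
\[
K^+=2K+[-x/2,x/2]+[-rk,rk],\qquad k^+=x'+2rk\in2K^+ .
\]
Since $k\in2K$, for every site $y\in K^+$ the vector $k^++y-k$ has the form in \eqref{tube}. The sites of $K^+$ are covered by at most $CR$ sets $y+K$ with $y\in K^+\cap\ZZ^d$. Travel first from $0$ to $k^++y-k$, and then use \eqref{access} to reach all of $k^++y+K$. The last bound in \eqref{orlicz} finishes the proof.
\end{proof}

\subsection{Construction of ``stable'' scales}

Fix $R$ so large that
\begin{equation}\label{Rchoice}
(d/\chi)\log\lambda\le\tfrac1{10}\log(R/2).
\end{equation}
Let $K_0=[-100A,100A]^d$, with center $k_0=0$. Choose $s_0\ge\mu(e_1)$, not depending on $\rho$, for which $K_0$ is $s_0$-accessible, and put $s_j=\lambda^js_0$.

Suppose we have an $s_j$-accessible body $K_j$, with center $k_j$. We call $j$ \emph{stable} if $K_j$ has no cheap vector $x$ with $R\le|x|_{K_j}\le R+1$. To get $K_{j+1}$, apply Lemma \ref{lem:enlarge} with such an $x$ if there is one, and with $x=0$ otherwise. Let
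\[
n_j=\max_{x\in K_j}|x|,\qquad\gep_j=s_j/n_j .
\]
The body $K_j$ contains a site $y$ with $|y|\ge n_j/4$, and one of $k_j\pm y$ is at least as long as $y$. With \eqref{mlower}, this and the construction give
\begin{equation}\label{growth}
2n_j\le n_{j+1}\le CRn_j,\qquad n_j\le Cs_j^{1/\chi}.
\end{equation}
At an unstable step, $K_{j+1}$ contains at least $R/2$ translates of $K_j$ with disjoint interiors. But the volume of $K_J$ is at most $Cs_J^{d/\chi}$. So by \eqref{Rchoice}, for some $C_3=C_3(d,f,A)$,
\begin{equation}\label{density}
\#\{j<J:\ j\text{ is not stable}\}\le J/10+C_3\qquad\text{for all }J.
\end{equation}

\subsection{Properties of geodesics at a stable scale}

Fix a stable $j$, and drop it from the notation. A path $\pi$ from $y$ to $y'$ is \emph{lucky} if
\[
H(\pi)<q(y,y')-8s .
\]
A path consisting of one site is never lucky. A \emph{gauge} is a linear functional $\phi$ with $\max_K\phi=1$. We first show that a thin strip rarely contains a lucky path.

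\begin{lemma}\label{lem:lucky}
Let $\phi$ be a gauge, $t\in\RR$, and $a,b$ net points. Let $E$ be the event that the strip $\{|\phi-t|\le4/A\}$ contains a lucky path from some $y$ to some $y'$, with $[y]=a$ and $[y']=b$. Then $\bP(E)\le C/A$.
\end{lemma}

\begin{proof}
Take $z\in K$ with $\phi(z)=1$. For $1\le i\le A/30$ let $z_i$ be a site nearest to $10iz/A$. Then $|z_i|_K\le1/2$, and the translates of the strip by the $z_i$ are disjoint. So the corresponding translates of $E$ are independent.

If one of them occurs, some path from $a+K$ to $b+K$ has excess time less than $Q(b-a+2k)-8s$. By \eqref{access} and \eqref{orlicz}, outside an event of probability $4e^{-4}$ we have $H(a-k,y)\le4s$ for all sites $y\in a+K$, and $H(y',b+k)\le4s$ for all sites $y'\in b+K$. Together these give $H(a-k,b+k)<Q(b-a+2k)$, an event of probability at most $1-e^{-2}$. Hence
\[
(1-\bP(E))^{\lfloor A/30\rfloor}\ge e^{-2}-4e^{-4}>0.06 .\qedhere
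\]
\end{proof}

Let $\gamma$ be a finite self-avoiding path from $0$. Suppose it is divided into $h$ consecutive \emph{legs}, and each leg is given a gauge. We cut a leg with gauge $\phi$ into \emph{chunks}. A chunk starting at $y$ ends at the first later site $y'$ where one of the following happens:
\begin{itemize}
\item[(a)] $|y'-y|_K\ge R$;
\item[(b)] $|\phi(y'-y)|\ge1/A$, in which case the chunk is \emph{wide};
\item[(c)] the segment from $y$ to $y'$ has a lucky subpath;
\item[(d)] the leg ends.
\end{itemize}
A chunk stays in $y+(R+1)K$, and $|\phi(\cdot-y)|\le2/A$ along it. Without its last bond it has no lucky subpath. Since $q\ge0$, and a single bond has $H\ge-s_0$, we see that
\begin{equation}\label{floor}
\text{every subpath $\pi$ of a chunk has } H(\pi)\ge-9s .
\end{equation}
Let $\ell$ be the number of chunks in $\gamma$, and $\ell_w$ the number of wide ones. Our key estimate says that if $\gamma$ has small excess time, then a fixed fraction of its chunks are wide.

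\begin{proposition}\label{prop:key}
One can choose $A$, and a constant $A'$, depending only on $d$ and $R$, such that the following holds at each stable scale. There is an a.s.\ finite random variable $\ell_*$, with $\bP(\ell_*=0)\ge2/3$, such that for all $\gamma$ and all choices of legs and gauges,
\begin{equation}\label{key}
\frac{|\Delta\gamma|_K}{R+1}\le\ell\le\frac{2H(\gamma)^+}{s}+20\ell_w+A'h+\ell_* .
\end{equation}
\end{proposition}

\begin{proof}
The first inequality is clear. For the second we begin by counting chunks of type (c).

Fix a set $\Phi$ of at most $(CAR)^d$ gauges, such that every gauge $\phi$ is within $1/(A(R+1))$ of some $\tilde\phi\in\Phi$, uniformly on $K$. Take $A'\ge20$ with $2^{A'}\ge(A+2)(CAR)^d$. To a chunk starting at $y$ we attach the \emph{code}
\[
(a,\tilde\phi,i)=\big([y],\tilde\phi,\lfloor A\tilde\phi(y)\rfloor\big).
\]
The chunk lies in the strip $\{|\tilde\phi-i/A|\le4/A\}$, and the net points of its sites lie in $a+(R+2)K$. There are at most $C_R:=(4R+9)^d$ net points there. If the chunk is of type (c), then the strip contains a lucky path whose endpoints have net points among these. This is a decreasing event determined by the code. By Lemma \ref{lem:lucky} its probability is at most $CC_R^2/A$.

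Let $\mathcal F_\ell$ be the event that some $\gamma$, with some legs and gauges, has exactly $\ell$ chunks, at most $\ell/A'$ legs, and at least $\ell/40$ chunks of type (c). There are at most $4^\ell$ ways to say which chunks begin legs and which are of type (c). Given one code, the next has at most $7C_R$ possible values within a leg, and at most $2^{A'}C_R$ at the start of a new leg. Altogether there are at most $(56C_R)^\ell$ possibilities. Lucky subpaths of different chunks have no bond in common. By the van den Berg--Kesten inequality \cite{BK85}, the probability that decreasing events occur disjointly is at most the product of their probabilities. So
\[
\bP(\mathcal F_\ell)\le(56C_R)^\ell\,(CC_R^2/A)^{\ell/40}\le4^{-\ell},
\]
where we now fix $A$ large enough. Let $\ell_*$ be the largest $\ell$ for which $\mathcal F_\ell$ occurs, or $0$ if there is none. It has the stated properties.

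Next consider a chunk of none of the types (b), (c), (d). Its displacement has $K$-norm in $[R,R+1]$, and each of its subpaths has $H\ge q-8s\ge-8s$. Suppose its excess time were at most $s$. Then each subpath would have $H\le17s$, and hence $q\le25s$ at its endpoints. The displacement would be cheap, contradicting stability. So such a chunk has $H>s$.

If $\ell>A'h+\ell_*$, then at most $\ell/40$ chunks are of type (c). Using \eqref{floor} for the chunks of types (b)--(d),
\[
H(\gamma)\ge s\ell-10s\big(\ell_w+\ell/40+h\big),
\]
and \eqref{key} follows.
\end{proof}

From now on constants may depend on $R$ and $A$, which have been fixed in terms of $d$ and $f$. For $u\in\partial\mB$ let $\gamma_N^u$ be the geodesic from $0$ to a site nearest to $Nu$. Almost surely
\begin{equation}\label{long}
H(\gamma_N^u)=(1-\rho(u))N+o(N).
\end{equation}
Also, $\gamma_N^u$ a.s.\ has at most $CN$ bonds for large $N$. Indeed, if $\theta$ is such that $\bE e^{-\theta\tau_e}<1/(4d)$, a union bound shows that every long self-avoiding path from $0$ has passage time at least $c$ times its length.

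\begin{lemma}\label{lem:long}
There is $c_1>0$ such that the following hold for every stable $j$, almost surely for all large $N$.
\begin{itemize}
\item[(i)] Let $u\in\partial\mB$ be fixed, with $1-\rho(u)\le\gep_j$. Then $\gamma_N^u$ can be cut into at most $CN/n_j$ chunks. Consequently $n_ju\in CK_j$.
\item[(ii)] Let $h_j=\lfloor c_1N/n_j\rfloor$. For any division of $\gamma_N^v$ into at most $h_j$ legs, and any gauges, there are at least $h_j$ wide chunks.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), take $b\in K_j$ with $|b|=n_j$, and use one leg with the gauge $\phi(x)=x\cdot b/n_j^2$. A wide chunk has at least $n_j/A$ bonds, so $\ell_w\le CN/n_j$. By \eqref{long} and the second inequality in \eqref{key}, $\ell\le CN/n_j$. The first inequality in \eqref{key} then gives $|u|_{K_j}\le C/n_j$.

For (ii), \eqref{key} and \eqref{long} give $cN/n_j\le o(N)+20\ell_w+A'h_j$. It suffices to take $c_1$ small.
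\end{proof}

\subsection{The limit shape: proof of Theorem \ref{shape}}

Let $Px=x-\rho(x)v$, and define the \emph{aspect ratio} of $K_j$ by
\[
\alpha_j=\frac1{n_j}\max_{x\in K_j}|Px|\in(0,C].
\]

\begin{lemma}\label{lem:aspect}
For every stable $j$ we have $\alpha_j\le C2^{-cj}$.
\end{lemma}

\begin{proof}
Fix a stable $i$. We stretch the directions transverse to $v$, by using the inner product
\[
\langle x,y\rangle_*=\rho(x)\rho(y)+\alpha_i^{-2}\,Px\cdot Py
\]
and its norm $|\cdot|_*$. Then $|x|_*\le Cn_i$ on $K_i$. Let $\Lambda(h)$ be the maximum of $\sum_a|\Delta\pi_a|_*$ over all divisions of $\gamma_N^v$ into at most $h$ consecutive pieces $\pi_a$. We only ever consider finitely many scales at once, and take $N$ large for all of them. Refining a division by the chunks of Lemma \ref{lem:long}(i) at scale $i$, we get
\begin{equation}\label{budget}
\Lambda(3h_i)\le Cn_i(3h_i+CN/n_i)\le CN .
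\end{equation}

\begin{clm}\label{clm:mono}
If $j>i$ is stable, then $\alpha_j\le C\alpha_i$.
\end{clm}

Take $b\in K_j$ with $|Pb|=\alpha_jn_j$, and use one leg with the gauge $\phi(x)=Px\cdot Pb/|Pb|^2$. By Lemma \ref{lem:long}(ii) there are $h_j$ chunks $\pi$ with $|P\Delta\pi|\ge\alpha_jn_j/A$. They belong to a division with at most $3h_j$ pieces. So $\Lambda(3h_j)\ge cN\alpha_j/\alpha_i$, and \eqref{budget} proves the claim.

\begin{clm}\label{clm:bend}
If $j>i$ is stable and $\alpha_j\ge\alpha_i/2$, then $\Lambda(3h_j)\ge\Lambda(h_j)+cN$.
\end{clm}

In the proof of this claim, all geometric terms refer to $\langle\cdot,\cdot\rangle_*$. By Claim \ref{clm:mono}, $K_j$ lies in a ball of radius $Cn_j$. By Lemma \ref{lem:long}(i) it contains $cn_jv$. It also contains the point $b$ above, which is at distance at least $n_j/2$ from $\RR v$. These two vectors span a parallelogram of area at least $cn_j^2$. Hence for \emph{every} line through $0$, some point of $K_j$ is at distance at least $cn_j$ from that line.

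Take as legs the pieces of a division attaining $\Lambda(h_j)$. Consider a leg, and let $e$ be the unit vector along its displacement. There is a unit vector $e'$ orthogonal to $e$ with $\max_{K_j}\langle e',\cdot\rangle_*\ge cn_j$. Give the leg the gauge proportional to $\langle e',\cdot\rangle_*$. Subdividing this leg into pieces with displacements $z_a$ increases the total length by
\[
\sum_a\big(|z_a|_*-\langle e,z_a\rangle_*\big)\ge\sum_a\frac{\langle e',z_a\rangle_*^2}{2|z_a|_*}.
\]
A piece which is a wide chunk contributes at least $cn_j$ to the right side. By Lemma \ref{lem:long}(ii) we can select $h_j$ wide chunks. Cutting the legs at their endpoints gives at most $3h_j$ pieces, and adds at least $cn_jh_j\ge cN$ to the length. This proves Claim \ref{clm:bend}.

\smallskip
By \eqref{growth} we have $3h_{j+2}\le h_j$. So Claim \ref{clm:bend} and \eqref{budget} show that at most $C$ stable indices $j>i$ have $\alpha_j\ge\alpha_i/2$. Let $i_0$ be the first stable index, and let $i_{a+1}$ be the first stable index after $i_a$ with $\alpha_{i_{a+1}}<\alpha_{i_a}/2$. Suppose $j$ is stable and $i_a\le j<i_{a+1}$. Then $\alpha_j\le C2^{-a}$ by Claim \ref{clm:mono}. There are at most $C(a+1)$ stable indices up to $j$, so $a\ge cj-C$ by \eqref{density}.
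\end{proof}

\smallskip
Item (i).
Let $u\in\partial\mB$ with $\rho(u)\ge0$. Then $1-\rho(u)=\mu(u)-\mu(\rho(u)v)\le\mu(Pu)$, and therefore $|u-v|\le C|Pu|$. So by Lemmas \ref{lem:long}(i) and \ref{lem:aspect}, for stable $j$,
\begin{equation}\label{cap}
1-\rho(u)\le\gep_j\wedge1\quad\Longrightarrow\quad|u-v|\le C2^{-cj}.
\end{equation}
For all $J\ge C$ there is a stable $j\in[J/2,J]$, by \eqref{density}. By \eqref{growth} it has $\gep_j\ge2^{-CJ}$. Thus $1-\rho(u)\le2^{-CJ}$ implies $|u-v|\le C2^{-cJ}$. The constants do not depend on $v$ or $\rho$, and Theorem \ref{shape}(i) follows.

We can also apply \eqref{cap} to a point $u$ with $|u-v|=c(\gep_j\wedge1)$. This shows that
\begin{equation}\label{epsdecay}
\gep_j\le C2^{-cj}\qquad\text{for all large stable }j .
\end{equation}

\smallskip
Item (ii).
Suppose $\mu$ is not differentiable at $v$. Then there are a vector $e$, and functionals $\rho_+,\rho_-$ supporting at $v$, such that $\psi=\rho_+-\rho_-$ has $\psi(e)=1$ and
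\[
\mu(v\pm te)-\rho_\pm(v\pm te)=o(t)\qquad\text{as }t\downarrow0 .
\]
Carry out the construction for both functionals, with the same $s_j$. Call the resulting excess times $H_\pm$ and the radii $n_j^\pm$. By \eqref{density}, infinitely many $j$ are stable for both. Replacing $e$ by $-e$ if necessary, we may assume that $n_j^+\le n_j^-$ for infinitely many of these. Consider such a $j$, and let $K_j,n_j,\gep_j,h_j$ refer to $\rho_+$. Put $W=\max_{K_j}\psi$.

Fix a large $M$. By \eqref{epsdecay}, when $j$ is large Lemma \ref{lem:long}(i) applies to the direction of $v+M\gep_je$. Since $\psi(v)=0$, this gives $W\ge cMs_j$.

On the other hand, apply Lemma \ref{lem:long}(ii) with the gauge $\psi/W$. It gives a division of $\gamma_N^v$ into at most $3h_j$ pieces $\pi_a$, with
\[
\sum_a|\psi(\Delta\pi_a)|\ge h_jW/A .
\]
For either sign, refine this division by the chunks of Lemma \ref{lem:long}(i) for $\rho_\pm$. By \eqref{floor}, the negative parts of the $H_\pm(\pi_a)$ sum to at most $9s_j(3h_j+CN/n_j^\pm)\le Cs_jh_j$. As $H_\pm(\gamma_N^v)=o(N)$, we get $\sum_a|H_\pm(\pi_a)|\le Cs_jh_j$. But $\psi(\Delta\pi)=H_-(\pi)-H_+(\pi)$, so $W\le Cs_j$. For large $M$ this is a contradiction, which proves Theorem \ref{shape}(ii).

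\subsection{Conclusion of the proofs of Theorems \ref{main} and \ref{wander}}

The passage times have an exponential moment and no atom. So by results of Kesten \cite{Ke93} and Alexander \cite{Al97}, for $|x|\ge2$ and $0\le t\le c|x|$,
\[
\bP\big(|T(0,x)-\bE T(0,x)|\ge t|x|^{1/2}\big)\le Ce^{-ct},\qquad\bE T(0,x)\le\mu(x)+C|x|^{1/2}\log|x| .
\]
Let $E_r$ be the event that $|T(y,z)-\mu(z-y)|\le r^{2/3}$ for all sites $y,z\in r\mB$. Use these bounds when $|z-y|\ge r^{1/2}$, and a fixed shortest lattice path otherwise. This gives
\begin{equation}\label{conc}
\bP(E_r^c)\le C\exp(-cr^{1/6}).
\end{equation}
In particular, a.s.\ $E_r$ occurs for all large integers $r$.

Suppose $E_r$ occurs, $x,y,z\in r\mB$, and $y\ne x$ lies on the geodesic from $x$ to $z$. Let $\rho$ be supporting at $\hat{z-x}$. Then
\[
3r^{2/3}\ge\mu(y-x)+\mu(z-y)-\mu(z-x)\ge\mu(y-x)-\rho(y-x).
\]
So by Theorem \ref{shape}(i), where we may take $p\ge1$,
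\begin{equation}\label{angle}
\big|\hat{y-x}-\hat{z-x}\big|\le C\big(r^{2/3}/\mu(y-x)\big)^{1/p}.
\end{equation}
Put $\delta=1/(3p)$.

\begin{lemma}\label{lem:straight}
Almost surely there is $r_1<\infty$ with the following property. Whenever $y$ lies on the geodesic from $x$ to $z$, and $\mu(y-x)\ge\max\{r_1,\mu(x)\}$, we have
\[
\big|\hat{y-x}-\hat{z-x}\big|\le C\mu(y-x)^{-\delta}.
\]
\end{lemma}

\begin{proof}
Let $y_0=y$. Let $y_{i+1}$ be the first site after $y_i$ on the geodesic with $\mu(y_{i+1}-x)\ge2\mu(y_i-x)$. If there is none, put $y_{i+1}=z$ and stop. Apply \eqref{angle} to $x,y_i,y_{i+1}$ with $r=\lceil5\mu(y_i-x)\rceil$, and sum the resulting geometric series.
\end{proof}

\smallskip
Theorem \ref{main}, items (i) and (ii).
Along any semi-infinite geodesic, Lemma \ref{lem:straight} shows that $\hat{x_n-x_0}$ is a Cauchy sequence, with the rate stated in (i). For (ii), take a subsequential limit of the geodesics from $x$ to sites nearest to $Nv$. It is a semi-infinite geodesic. By Lemma \ref{lem:straight}, its distant sites $y$ satisfy $|\hat{y-x}-v|\le C\mu(y-x)^{-\delta}$.

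\smallskip
Theorem \ref{main}, item (iii).
Let $\Gamma=(x_0,x_1,\dots)$ have direction $v$. Let $w$ be a distant site, and put $r=\mu(w)^{5/4}$. For $x\in\{0,w\}$ and large $n$, let $y^x$ be the first site on the geodesic from $x$ to $x_n$ with $\mu(y^x-x)\ge r$. By the triangle inequality,
\[
T(0,y^0)-T(w,y^0)\le T(0,x_n)-T(w,x_n)\le T(0,y^w)-T(w,y^w).
\]
Each outer expression equals $\mu(y)-\mu(y-w)+O(|w|^{5/6})$, with $y=y^0$ or $y=y^w$. By Lemma \ref{lem:straight}, $|y/r-v|\le Cr^{-\delta}+C|w|/r$ for all large $n$. By Theorem \ref{shape}(ii) the convex function $\mu$ is differentiable away from $0$, and so its gradient is continuous there. Hence $\mu(y)-\mu(y-w)=\rho_v(w)+o(|w|)$. Letting $n\to\infty$ proves (iii).

\smallskip
Theorem \ref{wander}, item (i).
Let $|x|$ be large, and suppose $E_r$ occurs with $r=\lceil3\mu(x)\rceil$. The geodesic from $0$ to $x$ stays in $2\mu(x)\mB$, since its first site $y$ outside would have $T(0,y)>T(0,x)$. By \eqref{angle}, each of its sites $y\neq0$ is within $\mu(y)|\hat y-\hat x|\le Cr^{1-\delta}$ of the line $\RR x$. Now use \eqref{conc}.

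\smallskip
Theorem \ref{wander}, item (ii).
Let $v$ be a point of $\partial\mB$ closest to $0$. Then $\mu(x)\le|x|/|v|$, and the supporting functional at $v$ is $\rho(x)=x\cdot v/|v|^2$. For $e\perp v$ with $|e|=|v|$ we have $\rho(v+te)=1\le\mu(v+te)\le1+t^2/2$. So Lemma \ref{lem:long}(i) applies to the direction of $v+te$ whenever $|t|\le\sqrt{\gep_j}$. Since $K_j$ is convex and symmetric, for large stable $j$
\begin{equation}\label{ball}
K_j\text{ contains the Euclidean ball about $0$ of radius }c\sqrt{s_jn_j}.
\end{equation}

Fix a small constant $\eta\in(0,1)$. We claim that for infinitely many stable $j$ there is $j'\in(j,3j/2]$ with $\gep_{j'}\le\eta\gep_j$. Indeed, by \eqref{density} there is a sequence of large stable indices with $j_{a+1}\in[1.2j_a,1.5j_a]$. If the claim failed we would have $\gep_{j_a}\ge c\eta^a$, contradicting \eqref{epsdecay}.

For such a $j$ take the smallest $j'$, and a site $x\in k_{j'}+K_{j'}$ with $n_{j'}/4\le|x|\le3n_{j'}$. We have $\gep_{j'}\le\eta\gep_j\le\gep_{j'-1}$, so by \eqref{growth}
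\begin{equation}\label{xsize}
\frac{s_{j'}}{4\eta s_j}\,n_j\le|x|\le\frac{Cs_{j'}}{\eta s_j}\,n_j\le\frac C\eta\,s_j^{1/2}n_j .
\end{equation}
Apply Proposition \ref{prop:key} at scale $j$ to the geodesic from $0$ to $x$. Use one leg, with a gauge vanishing on $x$. With probability at least $2/3-2e^{-4}>1/2$ we have both $\ell_*=0$ and $H(0,x)\le4s_{j'}$. In that case \eqref{key} and \eqref{xsize} give
\[
\frac{s_{j'}}{4(R+1)\eta s_j}\le\frac{8s_{j'}}{s_j}+20\ell_w+A' .
\]
If $\eta$ was chosen small enough, this forces $\ell_w\ge1$. By \eqref{ball}, one endpoint of a wide chunk is at distance at least $c\sqrt{s_jn_j}$ from $\RR x$. Using \eqref{xsize}, and then $|x|\le Cs_j^{2/\chi}$ from \eqref{growth}, we get
\[
D(x)\ge c\sqrt{s_jn_j}\ge c|x|^{1/2}s_j^{1/4}\ge c|x|^{1/2+\chi/8}.
\]
Since $|x|\to\infty$ with $j$, this proves Theorem \ref{wander}(ii), after decreasing $\delta$ if necessary.

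\begin{thebibliography}{ADH17}

\bibitem[AH16]{AH16} Ahlberg, D. and Hoffman, C., \textit{Random coalescing geodesics in first-passage percolation}, (2016), arXiv:1609.02447.

\bibitem[Al97]{Al97} Alexander, K. S., \textit{Approximation of subadditive functions and convergence rates in limiting-shape results}, Ann. Probab. {\bf 25} (1997), pp.~30--55.

\bibitem[Al23]{Al23} Alexander, K. S., \textit{Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension}, Electron. J. Probab. {\bf 28} (2023).

\bibitem[AB18]{AB18} Alexander, K. S. and Berger, Q., \textit{Geodesics toward corners in first passage percolation}, J. Stat. Phys. {\bf 172} (2018), arXiv:1709.09072.

\bibitem[ADH17]{ADH17} Auffinger, A., Damron, M. and Hanson, J., \textit{50 Years of First-Passage Percolation}, University Lecture Series {\bf 68}, Amer. Math. Soc., 2017.

\bibitem[BK85]{BK85} van den Berg, J. and Kesten, H., \textit{Inequalities with applications to percolation and reliability}, J. Appl. Probab. {\bf 22} (1985), pp.~556--569.

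\bibitem[BH21]{BH21} Brito, G. and Hoffman, C., \textit{Geodesic rays and exponents in ergodic planar first passage percolation}, in In and Out of Equilibrium 3, Birkh\"auser, 2021.

\bibitem[DH14]{DH14} Damron, M. and Hanson, J., \textit{Busemann functions and infinite geodesics in two-dimensional first-passage percolation}, Comm. Math. Phys. {\bf 325} (2014), pp.~917--963.

\bibitem[DeH91]{DeH91} Dekking, F. M. and Host, B., \textit{Limit distributions for minimal displacement of branching random walks}, Probab. Theory Related Fields {\bf 90} (1991), pp.~403--426.

\bibitem[HN01]{HN01} Howard, C. D. and Newman, C. M., \textit{Geodesics and spanning trees for Euclidean first-passage percolation}, Ann. Probab. {\bf 29} (2001), pp.~577--623.

\bibitem[JRS26]{JRS26} Janjigian, C., Rassoul-Agha, F. and Sepp\"al\"ainen, T., \textit{Differentiability of the shape function in the planar corner growth model}, (2026), arXiv:2611.33433.

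\bibitem[Jo90]{Jo90} Jones, P. W., \textit{Rectifiable sets and the traveling salesman problem}, Invent. Math. {\bf 102} (1990), pp.~1--15.

\bibitem[KR80]{KR80} Karlin, S. and Rinott, Y., \textit{Classes of orderings of measures and related correlation inequalities. I}, J. Multivariate Anal. {\bf 10} (1980), pp.~467--498.

\bibitem[Ke93]{Ke93} Kesten, H., \textit{On the speed of convergence in first-passage percolation}, Ann. Appl. Probab. {\bf 3} (1993), pp.~296--338.

\bibitem[LNP96]{LNP96} Licea, C., Newman, C. M. and Piza, M. S. T., \textit{Superdiffusivity in first-passage percolation}, Probab. Theory Related Fields {\bf 106} (1996), pp.~559--591.

\bibitem[LV07]{LV07} Lov\'asz, L. and Vempala, S., \textit{The geometry of logconcave functions and sampling algorithms}, Random Structures Algorithms {\bf 30} (2007), pp.~307--358.

\bibitem[Ne95]{Ne95} Newman, C. M., \textit{A surface view of first-passage percolation}, Proc. Int. Congress of Mathematicians (Z\"urich, 1994), Birkh\"auser, 1995, pp.~1017--1023.

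\bibitem[NP95]{NP95} Newman, C. M. and Piza, M. S. T., \textit{Divergence of shape fluctuations in two dimensions}, Ann. Probab. {\bf 23} (1995), pp.~977--1005.

\bibitem[OAI26]{OAI26} OpenAI, \textit{Strict convexity and differentiability of the planar exponential first-passage limit shape}, preprint (2026), github.com/openai/math.

\bibitem[Pr73]{Pr73} Pr\'ekopa, A., \textit{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) {\bf 34} (1973), pp.~335--343.

\bibitem[St65]{St65} Strassen, V., \textit{The existence of probability measures with given marginals}, Ann. Math. Statist. {\bf 36} (1965), pp.~423--439.

\bibitem[SW85]{SW85} Stromquist, W. and Woodall, D. R., \textit{Sets on which several measures agree}, J. Math. Anal. Appl. {\bf 108} (1985), pp.~241--248.

\end{thebibliography}
\end{document}
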